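\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\def\Ex{\mathbb{E}}
\def\TM{\mathfrak{M}}
\def\Lk{\mathcal{L}}
\def\one{\mathbf{1}}
\def\yv{\boldsymbol{y}}
\def\xv{\boldsymbol{x}}
\def\wv{\boldsymbol{w}}
\def\Hm{\boldsymbol{H}}

\begin{document}

\title{The Capacity Region of the Two-User Fading MIMO Broadcast Channel Is Uncomputable for a Fixed Number of Antennas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-user Gaussian multiple-input multiple-output (MIMO) broadcast channel is considered under ergodic fading, with the channel state known only at the receivers. For single-antenna terminals, its capacity region is known to within a constant number of bits for every fading distribution. It is shown that this cannot be extended to all antenna configurations. There is a fixed integer $M$ such that, with $M$ antennas at each terminal, no algorithm approximates the largest achievable value of $R_1+2R_2$ to within a constant gap, or to within any computable gap that is $o(\log \mathrm{SNR})$. This holds even when the fading takes finitely many rational values. The proof builds a channel in which the codeword of one user acts as fading dirt for the other. Every nearly optimal code for this channel pairs up the channel uses according to a family of permutations, and the best such family decides whether a given Turing machine halts.
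\end{abstract}

\section{Introduction}

When the transmitter knows the channel, dirty paper coding achieves the capacity region of the Gaussian MIMO broadcast channel (BC)~\cite{WSS}. Much less is known under fast fading with channel state information at the receivers only (CSIR). For single-antenna terminals, Tuninetti and Shamai~\cite{TS} gave an inner bound with Gaussian inputs, and Abbe and Zheng~\cite{AZ} showed that Gaussian inputs can be improved upon. Tse and Yates~\cite{TY} found the region to within $6.386$ bits per user for all fading distributions. With several antennas, Jafar and Goldsmith~\cite{JG} bounded the isotropic vector BC by a scalar one, and degrees-of-freedom regions for symmetric fading appear in~\cite{HJSV,VV}. Bennatan and Burshtein~\cite{BB} and Hindy and Nosratinia~\cite{HN} derived inner bounds from the fading dirty paper channel. The latter work, which is our starting point, seeks constant-gap results and leaves the capacity of the fading MIMO BC open.

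Undecidable problems are known in network coding~\cite{Li} and for channels with memory~\cite{EP}. For the memoryless two-receiver BC, Huang, Liu and Liu~\cite{HLL} recently showed that Marton's inner bound~\cite{Marton} is not tight. Their gain is very small, and it leaves room both for a better formula and for a constant-gap approximation of the Gaussian channel.

This paper rules out both for the fading MIMO BC. The channel has two users, private messages, Gaussian noise and a fixed number of antennas. Only the fading distribution and the power vary. We show that no algorithm can bound its capacity region from outside to within a constant gap. The number of antennas is large and we do not optimize it. The fading distributions are not isotropic, so the isotropic model of~\cite{HN} is not covered.

The one deep external result we use is the undecidability of subgroup tests, due to Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV}, which builds on~\cite{MIP}. Several other ideas are borrowed. Rounding a Gaussian channel follows~\cite{BT}, and our collision counts are close to the aligned images of~\cite{DJ}. Fading dirt was studied in~\cite{RS}, and the tradeoff between rate and disturbance in~\cite{BE}. The spectral step adapts~\cite{Fri,FKN}, and computing by local rules is standard in tiling theory~\cite{Rob}.

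Section~\ref{sec:prelim} gives the model and the main theorem. Section~\ref{sec:perm} states an undecidable problem with a fixed number of permutations. Section~\ref{sec:views} converts it into a problem about three linear observations of a codeword, and Section~\ref{sec:BC} embeds these in a BC. Section~\ref{sec:conc} concludes.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and Definitions}

Logarithms are in base $2$, $[q]=\{0,\dots,q-1\}$, and $a^+=\max\{a,0\}$. For a nonnegative vector $t$ we write $t(A)=\sum_{p\in A}t_p$ and $|t|=\sum_p t_p$. The symbols $\wedge,\vee$ denote coordinatewise minimum and maximum, and $\one_A$ is the indicator of $A$. A channel use is called a \emph{slot}. The letters of a word are applied in the order written, and a \emph{derangement} is a permutation without fixed points.

All entropies and mutual informations are conditioned on the fading states. Inside an entropy, a noiseless real vector stands for its coordinatewise integer part. The following standard facts are used throughout.

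\begin{lemma}
\label{lem:round}
Consider vectors with $O(n)$ coordinates.
\begin{enumerate}
\item If two vectors differ by $O(1)$ in every coordinate, each determines the other up to $O(n)$ bits.
\item If $\wv$ is independent standard Gaussian noise, then $I(W;A+\wv|W')=I(W;\lfloor A\rfloor|W')+O(n)$.
\item Suppose $\Ex\|\xv\|^2=O(nq^2)$ and the rows of $\Hm$ have $\ell_1$ norm $O(1)$. Replacing $\xv$ by $\lfloor\xv\rfloor \bmod q$ changes $I(W;\lfloor\Hm\xv\rfloor)$ by $O(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim is immediate. The second holds because $I(A;A+\wv|\lfloor A\rfloor,W')$ and $H(\lfloor A\rfloor|A+\wv)$ are $O(n)$. The third follows from the first and from $H(\lfloor \xv/q\rfloor)=O(n)$.
\end{proof}

\subsection{Subgroup Tests}

Let generators $s_1,\dots,s_k$ act as permutations on a nonempty finite set. A \emph{clause} is a disjunction of statements $w(x)=x$ or $w(x)\ne x$, where $w$ is a word in the generators and their inverses.

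\begin{theorem}[\cite{BCLV,BCV}]
\label{thm:AL}
There is an algorithm that maps a Turing machine $\TM$ to finitely many generators and clauses with the following properties. If $\TM$ halts, then in some finite action every point satisfies every clause. If $\TM$ does not halt, then there is $\epsilon_0>0$ such that in every finite action at least a fraction $\epsilon_0$ of the points violate some clause.
\end{theorem}

This is the main theorem of~\cite{BCV}, composed with the reduction from tailored games to subgroup tests in~\cite{BCLV}. We have written the conjunction of the challenges of the test in conjunctive normal form.

\subsection{System Model}

The received signals are
\begin{equation}
\yv_{k,i}=\Hm_{k,i}\,\xv_i+\wv_{k,i},\qquad k=1,2,
\label{eq:model}
\end{equation}
where $\xv_i\in\mathbb{R}^M$ and the noise is standard Gaussian. The $M\times M$ channel matrices are i.i.d.\ over time. Receiver $k$ knows $\Hm_{k,i}$, while the transmitter knows only their distribution. The messages $W_1,W_2$ are independent and private, and $\Ex\|\xv\|^2\le nP$ over $n$ slots.

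An \emph{instance} consists of an integer $P$ and a fading distribution with rational probabilities on finitely many matrices with rational entries in $[0,1]$. Let $C$ be the maximum of $R_1+2R_2$ over its capacity region.

\begin{theorem}
\label{thm:main}
There is an integer $M$ with the following property. Let $f$ be any computable nonnegative integer function with $f(P)=o(\log P)$. No algorithm can, for every instance of~\eqref{eq:model} with $M$ antennas per terminal, list valid upper bounds on $C$ whose infimum is at most $C+f(P)$. In particular, no algorithm approximates $C$ to within $f(P)$ bits.
\end{theorem}

\section{A Universal Permutation Problem}
\label{sec:perm}

In Theorem~\ref{thm:AL} the generators and clauses depend on the machine. To keep the number of antennas fixed, we move all of this dependence into one integer $N$.

A \emph{positive clause} is a list of nonempty words without inverses. It holds at $x$ if one of its words fixes $x$. Given permutations $\rho,z,z_0,z_1$ and an integer $N\ge2$, put $\beta_1=1/N$, $\beta_0=1-1/N$ and
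\[
\partial_\nu I=\big(\rho(I)\cup\rho^{-1}(I)\cup z(I)\cup z_\nu(I)\big)\setminus I .
\]
A set $I$ is \emph{overloaded} if, for $\nu=0$ or $\nu=1$,
\begin{equation}
3\,|I\cap\rho(I)|+|\partial_\nu I|>(4+\beta_\nu)|I| .
\label{eq:over}
\end{equation}
An \emph{interval} is a set of the form $\{x,\rho(x),\dots,\rho^j(x)\}$.

\begin{lemma}
\label{lem:univ}
There are a fixed finite set $\mathcal G$ of generators containing $\rho,z,z_0,z_1$, a fixed finite list of positive clauses, and a computable map $\TM\mapsto N$ with the following properties.
\begin{enumerate}
\item If $\TM$ halts, then $\mathcal G$ has a finite action by derangements in which all clauses hold everywhere and no set is overloaded.
\item If $\TM$ does not halt, then there is $\epsilon_1>0$ such that in every finite action at least a fraction $\epsilon_1$ of the points are \emph{defective}. A point is defective if it is fixed by a generator, violates a clause, or lies in an overloaded interval of at most $N+2$ points.
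\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:univ}.
\end{proof}

\section{Three Views of a Codeword}
\label{sec:views}

We define three random linear observations $Y,Y',Z$ of an input $X$, called \emph{views}. The task is to make $H(Z)-H(Y)$ large while $Y$ can be recovered from the coarser view $Y'$. The first goal rewards repeating a symbol in two slots. The second forces the pattern of repetitions to solve the problem of Lemma~\ref{lem:univ}.

\subsection{Construction}

{\em Ports:} Each generator has a \emph{master color}. There are also \emph{private colors}, each attached to a generator:
\begin{itemize}
\item a \emph{bundle} of three colors for each occurrence of a letter in a clause, attached to that letter;
\item for each $\nu\in\{0,1\}$, three \emph{track} colors attached to $\rho$, and two \emph{probe} colors attached to $z$ and $z_\nu$.
\end{itemize}
Each color $c$ has two \emph{ports}, a tail $c^+$ and a head $c^-$. The number $L$ of ports is an absolute constant. Number them $1,\dots,L$ so that the two ports of each color add up to $L+1$.

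{\em States:} The state of a slot partitions ports into \emph{groups} $Q$ with \emph{capacities} $\kappa(Q)\ge1$. In the following list, every port not mentioned is a singleton group of capacity $1$.
\begin{itemize}
\item \emph{Hashed state} $a$, for $a=1,\dots,L$. Port $a$ is called hashed and belongs to no group.
\item \emph{Default state.} All ports are singletons.
\item \emph{Pair state} of a private color $c$ whose generator has master color $s$. The group $\{c^+,s^+\}$ has capacity $1$.
\item \emph{Start state} and \emph{end state} of a clause with $r$ words. In both, for any two consecutive letters of a word, the heads of the first bundle and the tails of the second form a \emph{relay group} of capacity $3$. In the start state, the tails of the first bundles of all $r$ words also form one \emph{start group} of capacity $2r-1$. In the end state, the heads of the last bundle of each word form an \emph{end group} of capacity $1$.
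\item \emph{Track state} $\nu$. The six ports of its track colors and the two tails of its probe colors form a group of capacity $4+\beta_\nu$.
\end{itemize}
Each hashed state has probability $\alpha=1/(4L)$, and the default state has probability $1/4$. The other states share the remaining probability equally.

{\em Parameters:} For an integer $u$ larger than an absolute constant, put
\[
m=u^{2L+1},\qquad \eta=1/m,\qquad \zeta_a=u^{-2a}\quad(a=1,\dots,L).
\]
Let $\ell\ge Nm^2$ be a multiple of $Nm$, and let $q=2^\ell$. Then $\log\ell=O(\eta\ell/u)$. Constants in $O(\cdot)$ are absolute. The symbol $o(\cdot)$ refers to $u\to\infty$ with $N$ fixed.

{\em Views:} Port $a$ carries a vector $X_a\in\mathbb R^3$. Let $A_aX_a$ and $F_QX_Q$ be linear forms in the coordinates of port $a$ and of group $Q$, with independent coefficients uniform on $[0,1]$. Independently, at most one port of the slot is \emph{erased}, port $a$ with probability $\zeta_a$. All these choices are independent across slots. In each slot,
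\begin{align*}
Y&=\big(A_aX_a \text{ for the hashed port, if any};\ X_a\text{ for all other ports}\big),\\
Y'&=\big(A_aX_a\text{ for all ports};\ q^{\kappa(Q)\eta-1}F_QX_Q\text{ for all groups}\big),\\
Z&=\big(X_a\text{ for all ports that are not erased}\big).
\end{align*}
Thus $Y'$ is a linear function of $Y$ with coefficients in $[0,1]$. Over $n$ slots, let $\Omega$ be the set of all $nL$ ports, $\omega$ the sequence of states, $S$ the set of hashed ports, and $R$ the set of erased ports.

\subsection{Entropies of the Views}

Let $X$ have coordinates in $[q]$ and be independent of the fading. For $t\in\{0,1/\ell,\dots,1\}^\Omega$, let $B_t(x)$ be the box containing $x$ that is, in port $p$, a dyadic cube of side $q^{t_p}$. For each possible value $x$ of $X$ define
\begin{gather*}
\gamma(t)=\frac1\ell\log\frac{\mathbb P(X\in B_t(x))}{\mathbb P(X=x)},\qquad
e(t)=m\big(\gamma(t)-|t|\big),\\
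c_\omega(t)=\sum_Q\Big(\kappa(Q)-m\big(1-\max_{p\in Q}t_p\big)\Big)^+,\\
\varphi(A)=\max_{t\le\one_A}e(t),\qquad \varphi'(\omega)=\max_t\big[e(t)-c_\omega(t)\big].
\end{gather*}
The sum is over the groups of all slots. Note that $\gamma$ is nondecreasing, $e(0)=0$, and $\varphi'(\omega)\ge\varphi(S)\ge0$. Let $\xi\ge 0$ be the least number such that
\begin{equation}
e(t)+e(t')\le e(t\vee t')+e(t\wedge t')+\xi\qquad\text{for all }t,t'.
\label{eq:super}
\end{equation}

\begin{lemma}
\label{lem:hash}
With expectations over $x$ and the fading, $\eta\ell\,\Ex\xi=O(n\log\ell)$ and
\begin{gather*}
H(X|Y)=\eta\ell\,\Ex\varphi(S)+O(n\log\ell),\qquad
H(X|Y')=\eta\ell\,\Ex\varphi'(\omega)+O(n\log\ell),\\
H(X|Z)=\ell\,\Ex\gamma(\one_R).
\end{gather*}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:hash}.
\end{proof}

\subsection{Inner Bound}

Put $\Delta=\eta\alpha^2L/2$.

\begin{theorem}
\label{thm:inner}
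If $\TM$ halts, then for some $n$ and all $u,\ell$ as above there is an input $X^\circ$ with $H(X^\circ|Z)=O(n\eta\ell/u)$, such that both $H(X^\circ|Y)$ and $H(X^\circ|Y')$ equal $n\ell\Delta+O(n\log\ell)$.
\end{theorem}

\begin{proof}
{\em Encoding:} Identify the slots with the points of the action in Lemma~\ref{lem:univ}, and give each color $c$ the permutation $\pi_c$ of its generator. A \emph{link} joins port $c^+$ of slot $i$ to port $c^-$ of slot $\pi_c(i)\ne i$. Both ends of a link carry the same vector. These vectors are independent and uniform on $[q]\times[q]\times q^{1-\eta}[q^\eta]$.

A link has both ends erased with probability $u^{-2L-2}=\eta/u$, which gives the bound on $H(X^\circ|Z)$. With $v_p=(1-m(1-t_p))^+$,
\begin{gather*}
\gamma(t)=\sum_{\text{links }\{p,p'\}}\big(2\,(t_p\wedge t_{p'})+\eta\,(v_p\wedge v_{p'})\big),\\
e(t)\le\sum_{\text{links }\{p,p'\}}v_p\wedge v_{p'} .
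\end{gather*}
The last bound is attained when $t$ indicates a union of links. Hence $\varphi(S)$ is the number of links inside $S$, and $\Ex\varphi(S)=\alpha^2nL/2$. By Lemma~\ref{lem:hash}, it remains to show that $\varphi'(\omega)\le\varphi(S)$.

Since $\kappa\ge1$, we have $c_\omega(t)\ge\sum_Q\kappa(Q)\max_{p\in Q}v_p$. Integrating over the level sets of $v$, it suffices to prove
\begin{equation}
|\Lambda|\le\sum_{Q\text{ meeting }\Lambda}\kappa(Q)
\label{eq:hall}
\end{equation}
for every set $\Lambda$ of links none of which lies inside $S$. We do so by charging links to groups that contain one of their ends.

{\em Singletons and pairs:} Charge every link with a singleton end to that end. The two links at a pair group $\{c^+,s^+\}$ lead to the same slot. There $s^-$ is either a singleton or hashed, and in the second case $c^-$ is a singleton. So at most one of the two links is left, and we charge it to the pair group.

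{\em Clauses:} Consider the three parallel links of a bundle. Each of their two sides lies wholly inside a start, relay or end group, or wholly outside. Call the bundle \emph{full} if both sides lie inside. If it is not full, at most one of its links is left, because a slot has at most one hashed port. Charge that link to the group at its other end.

The bundles of a word form one walk from each slot. If a full bundle is followed on its walk only by full bundles, charge two links to its tail side and one to its head side. Charge any other full bundle one link to its tail side and two to its head side.

An end group then receives at most $1$. A relay group receives at most $3$, since it gets $2$ from the following bundle only when it gets at most $1$ from the preceding one. The start group of slot $i$ gets $2$ from a word $w$ only if the whole walk is full. That walk ends at a slot in the end state, so $w(i)\ne i$. Some word of the clause fixes $i$, so the start group receives at most $2r-1$.

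{\em Tracks:} Fix $\nu$, and let $I$ be the set of slots whose track group of index $\nu$ meets a remaining link of $\Lambda$. Each such link is either a track link between two slots of $I$, or has a hashed end at a slot of $\partial_\nu I$. Their number is at most the left side of~\eqref{eq:over}, and hence at most $(4+\beta_\nu)|I|$. This proves~\eqref{eq:hall}.
\end{proof}

\subsection{Converse}

\begin{theorem}
\label{thm:outer}
Suppose that along a sequence $u\to\infty$, with any $n$ and any $\ell$ as above, there are discrete pairs $(X,V)$ independent of the fading, with the coordinates of $X$ in $[q]$, such that
\begin{align}
H(X|Y',V)-H(X|Y,V)&=o(n\eta\ell),\label{eq:h1}\\
H(X|Y,V)-H(X|Z,V)&\ge n\ell\Delta-o(n\eta\ell).\label{eq:h2}
\end{align}
Then $\TM$ halts.
\end{theorem}

The main step is to recover the links from an arbitrary input. For a set $\Lambda$ of disjoint pairs of ports, write $\varphi(\Lambda)$ for the value of $\varphi$ on their union.

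\begin{lemma}
\label{lem:rigid}
Under~\eqref{eq:h1} and~\eqref{eq:h2} there are a value of $(X,V)$ and a set $\Lk$ of disjoint links with the following properties, where $\varphi,\varphi'$ are formed from the law of $X$ given $V$.
\begin{enumerate}
\item[(a)] Each link joins the tail of a color in one slot to its head in another slot, and the links cover all but $o(n)$ ports.
\item[(b)] $\varphi(\Lambda)\ge|\Lambda|-o(n)$, uniformly over $\Lambda\subseteq\Lk$.
\item[(c)] $\Ex_\omega\varphi'(\omega)\le\alpha^2|\Lk|+o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:rigid}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
By (a), the links of color $c$ agree with a permutation $\pi_c$ of the slots at all but $o(n)$ slots. The master colors define an action of $\mathcal G$ in which each generator has $o(n)$ fixed points. Below we ignore the $o(n)$ slots near which some link is missing.

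Let $\Lk(S)$ be the set of links inside $S$, so that $\Ex|\Lk(S)|=\alpha^2|\Lk|$. Define the \emph{surplus} of $\Lambda\subseteq\Lk\setminus\Lk(S)$ as the left side of~\eqref{eq:hall} minus the right side. The surplus of a disjoint union is at least the sum of the surpluses. Applying (b) to $\Lambda\cup\Lk(S)$ gives
\[
\varphi'(\omega)\ge|\Lk(S)|+\mathrm{surplus}(\Lambda)-o(n).
\]
By (c), the largest surplus has expectation $o(n)$. We show that every kind of defect creates surplus with probability bounded away from zero.

{\em Pairs:} Suppose $\pi_c(i)\ne\pi_s(i)$ for a private color $c$ with master color $s$. With constant probability, slot $i$ is in the pair state of $c$ and the heads of both links are hashed. These two links then have surplus $1$. Different slots $i$ use different links, so there are only $o(n)$ such slots. We may now also ignore the slots near which a private color disagrees with its master.

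{\em Clauses:} Suppose no word of a clause fixes $i$. With constant probability, slot $i$ is in the start state and every other slot on the walks from $i$ is in the end state. If the $r$ words have total length $j$, the walks contain $3j$ links. The groups they meet have total capacity $(2r-1)+3(j-r)+r=3j-1$, so the surplus is $1$. Different slots again use different links, so only $o(n)$ slots violate a clause.

{\em Tracks:} Suppose an interval $I$ of at most $N+2$ points satisfies~\eqref{eq:over}. For each slot of $\partial_\nu I$, choose one track or probe link joining it to the track group of a slot of $I$. With probability bounded below in terms of $N$, all of $I$ is in track state $\nu$ and every chosen link is hashed at its outer end. These links, together with the track links inside $I$, have surplus at least $1/N$. When this happens for disjoint intervals, their link sets are disjoint. A maximal disjoint family of such intervals therefore has $o(n)$ members, and so these intervals cover $o(n)$ slots.

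Thus only $o(n)$ slots are defective, and $\TM$ halts by Lemma~\ref{lem:univ}.
\end{proof}

\section{Fading Broadcast Channel}
\label{sec:BC}

Let $M=10L+1$, and split the input of a slot as $(X,V,G)\in\mathbb R^{3L}\times\mathbb R^{4L}\times\mathbb R^{3L+1}$. Pad $Y$ with zeros to $3L$ coordinates. Let $B$ be a $(3L+1)\times3L$ matrix with independent entries uniform on $[0,1]$, and let $\chi$ be Bernoulli with mean $\vartheta$. Both are drawn afresh in each slot. With zero rows added to reach $M$ outputs, the channel is
\begin{equation}
\yv_1=(Y',\,V,\,G+BY)+\wv_1,\qquad \yv_2=(Z,\,\chi V)+\wv_2,
\label{eq:BC}
\end{equation}
and $P=4Mq^2$. The term $BY$ is dirt that the transmitter cannot cancel, because it does not know $B$. The signal $V$ balances the two receivers. Define
\[
d_1=5L+\eta\,\Ex\sum_Q\kappa(Q),\qquad d_2=3\Big(L-\sum_a\zeta_a\Big)+4L\vartheta,
\]
where the first sum is over the groups of one slot. Choose the rational number $\vartheta$ so that $d_2=d_1+\Delta$. Then $\vartheta\in[1/2,1]$. For inputs with coordinates in $[q]$,
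\begin{equation}
H(Y',V)\le n\ell d_1+O(n),\qquad H(Z,\chi V)\le n\ell d_2 .
\label{eq:max}
\end{equation}
Uniform inputs attain both bounds up to $O(n\log\ell)$. For the first, this follows from Lemma~\ref{lem:hash}, since $\gamma(t)=3|t|$ makes $e-c_\omega$ largest at $t=\one_\Omega$.

To obtain an instance, round all uniform coefficients down to multiples of $1/q$. For inputs of size $O(q)$ this moves each output by $O(1)$. By Lemma~\ref{lem:round}, we may therefore analyze the unrounded coefficients. Receiver $k$ knows only $\Hm_k$, but further conditioning on the other fading variables changes none of the mutual informations below. Put
\[
C^\star=\ell\,(3L+1+2d_2).
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\em Achievability:} Suppose $\TM$ halts, and treat the $n$ slots of Theorem~\ref{thm:inner} as one letter. Send $(X,V)=(X^\circ,0)+U$ together with $G$, where $U$ and $G$ have independent coordinates uniform on $[q]$. The power constraint holds. Use superposition coding~\cite{EK} with independent codebooks for $U$, $X^\circ$ and $G$. Both receivers first decode $U$. Receiver~1 then decodes $G$, and Receiver~2 decodes $X^\circ$. The layers $U$ and $X^\circ$ carry $W_2$.

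By Theorem~\ref{thm:inner} and Lemma~\ref{lem:round}, up to terms $O(n\eta\ell/u)$,
\begin{align*}
I(U;\yv_1)&\ge n\ell d_1-\big(H(X^\circ)-n\ell\Delta\big)=n\ell d_2-H(X^\circ),\\
I(U;\yv_2)&\ge n\ell d_2-H(X^\circ),\\
I(X^\circ;\yv_2|U)&\ge H(X^\circ),\\
I(G;\yv_1|U)&\ge n\ell(3L+1).
\end{align*}
The last line holds because, given $U$, the view $Y'$ determines $Y$ up to $O(n\log\ell)$ bits, so Receiver~1 can remove the dirt. Hence there is an absolute integer constant $c_0$ such that
\begin{equation}
\TM\text{ halts}\ \Longrightarrow\ C\ge C^\star-c_0\,\eta\ell/u .
\label{eq:yes}
\end{equation}

{\em Converse:} By Fano's inequality, there are arbitrarily long codes with
\[
n(C-1)\le I(W_1;\yv_1)+2I(W_2;\yv_2).
\]
By Lemma~\ref{lem:round}, at a cost of $O(n)$ we may assume that the inputs have coordinates in $[q]$ and that the outputs are noiseless and rounded.

We first show that the dirt cannot be hidden:
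\begin{equation}
H(G+BY)\ge H(Y)-O(n).
\label{eq:dirt}
\end{equation}
Condition on all fading variables other than $B$, and replace $Y$ by its integer part. Two values $(y,g)$ and $(y',g')$ give the same rounded output with probability at most $\prod_i\upsilon(y_i-y_i')$ over $B$, where $\upsilon(d)=\min\{1,(2/\|d\|_\infty)^{3L+1}\}$. Two applications of Jensen's inequality give
\[
H(Y)-H(G+BY)\le\Ex\log\frac{\sum_{y'}p(y')\prod_i\upsilon(Y_i-y_i')}{p(Y)}\le n\log\sum_{d\in\mathbb Z^{3L}}\upsilon(d)=O(n).
\]
The same argument applies conditionally on $(Y',V,W_1)$, which is independent of $B$. Therefore
\[
I(W_1;\yv_1)\le H(Y',V)+n\ell(3L+1)-H(Y,V|W_1)+O(n).
\]
Receiver~2 sees each port and each $V$ with probability at least $1/2$. The independence of the messages and Shearer's inequality then give
\[
I(W_1;Y,V)\le H(X,V|W_2)\le2H(Z,\chi V|W_2).
\]
Adding $2I(W_2;\yv_2)$ cancels this last term, and we obtain
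\begin{equation}
nC\le n\ell(3L+1)+2H(Z,\chi V)-\big[H(Y,V)-H(Y',V)\big]+O(n).
\label{eq:conv}
\end{equation}

Suppose $C\ge C^\star-o(\eta\ell)$ along a sequence $u\to\infty$. The bracket is at least $-O(n)$. By~\eqref{eq:max} and~\eqref{eq:conv}, the bracket is $o(n\eta\ell)$ and $H(Z,\chi V)\ge n\ell d_2-o(n\eta\ell)$. The first fact is~\eqref{eq:h1}. Together with~\eqref{eq:max}, the two facts give
\[
H(Z,V)-H(Y,V)\ge n\ell(d_2-d_1)-o(n\eta\ell),
\]
which is~\eqref{eq:h2}. Theorem~\ref{thm:outer} thus yields, for any choice $\ell=\ell(u)$,
\begin{equation}
\TM\text{ does not halt}\ \Longrightarrow\ \liminf_{u\to\infty}\frac{C^\star-C}{\eta\ell}>0 .
\label{eq:no}
\end{equation}

{\em Reduction:} Suppose an algorithm as in the theorem exists. Given $\TM$, compute $N$. For each $u$, search for an allowed $\ell$ with $f(P)\le\eta\ell/u$. One exists because $f(P)=o(\ell)$. Run the algorithm on all the resulting instances in parallel, and stop if it lists a bound smaller than $C^\star-c_0\eta\ell/u$. By~\eqref{eq:yes} this never happens if $\TM$ halts. By~\eqref{eq:no} it does happen if $\TM$ does not halt. The non-halting machines would then be recursively enumerable, which is false.

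Finally, adding $f(P)$ to an approximation within $f(P)$ gives an upper bound within $2f(P)$. So no such approximation exists either.
\end{proof}

\begin{corollary}
For this $M$, any inner or outer bound on $R_1+2R_2$ that an algorithm can evaluate to within one bit has an unbounded gap to capacity over the instances. This includes single-letter and finite-letter bounds that optimize mutual informations over finite alphabets of computable size.
\end{corollary}
\begin{proof}
A bounded gap would contradict Theorem~\ref{thm:main} with a constant $f$.
\end{proof}

\begin{remark}
The theorem needs fading at both receivers. If one channel matrix is fixed and known to the transmitter, Lemma~\ref{lem:round} reduces the channel, up to a constant gap, to a finite semi-deterministic BC. That channel has a computable single-letter capacity region~\cite{EK}.
\end{remark}

\section{Conclusion}
\label{sec:conc}

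For a fixed number of antennas, the capacity region of the two-user fading MIMO BC with CSIR cannot be computed, even to within a constant gap. The single-antenna approximation of~\cite{TY} therefore has no computable counterpart for general MIMO fading, and constant-gap results must restrict the fading distribution or the antenna configuration. It remains open how small $M$ can be, and whether the conclusion holds under isotropic fading.

\appendices

\section{Proof of Lemma~\ref{lem:univ}}
\label{app:univ}

We build a fixed system of local rules that reads the decimal digits of $N$ and runs them as a program.

\subsection{The program}

Take the generators and clauses of Theorem~\ref{thm:AL}. We simulate $s_j$ by the word $\rho^jg\rho^{-j}$ on special points called \emph{markers}. For each $j$, add the clause ``$s_j(x)$ is a marker''.

Encode the clauses in digits as follows. The digits $1,2,3,4$ stand for $g,g^{-1},\rho,\rho^{-1}$. A statement is written as its word $w$ followed by $5$, $6$ or $7$, according as it asserts that $w(x)=x$, that $w(x)\ne x$, or that $w(x)$ is a marker. Each clause ends with $8$, and the whole string starts with $0$. Let $N$ be the integer with these $K$ digits, least significant first.

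\subsection{The rules}

Consider permutations $\rho,\delta,g,r,z,z_0,z_1$ of a finite set. Each point has labels
\[
\mathrm{mark},\mathrm{tok},\mathrm{flag}\in\{0,1\},\qquad \mathrm{cnt},\mathrm{dig}\in\{\emptyset,0,\dots,9\},\qquad \mathrm{sheet}\in\mathbb Z_3 .
\]
Markers are the points with $\mathrm{mark}=1$, and tokens are those with $\mathrm{tok}=1$. A \emph{block} is an interval from one marker up to just before the next. The following rules do not depend on $\TM$.
\begin{enumerate}
\item $\delta$ commutes with $\rho$ and $g$ and preserves $\mathrm{mark}$. Both $\rho$ and $g$ preserve $\mathrm{dig}$.
\item $\mathrm{cnt}(x)$ is the number of tokens, modulo $10$, from the start of the block through $x$, and is $\emptyset$ if there are none. This is imposed by the one-step recursion along $\rho$. If $\rho(x)$ is a marker, then $\mathrm{dig}(x)=\mathrm{cnt}(x)$.
\item $\delta(x)$ is a token if and only if $\mathrm{dig}(x)=\emptyset$, or $x$ is a token with $\mathrm{cnt}(x)=0$. If $\mathrm{dig}(x)=\emptyset$, then $\mathrm{dig}(\delta(x))=0$.
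\item Suppose $\mathrm{dig}(x)\in\{0,\dots,4\}$ names the map $a$, where $0$ names the identity. Then $r(\delta(x))=\delta(a(r(x)))$ and $\mathrm{flag}(\delta(x))=\mathrm{flag}(x)$. For every other value of $\mathrm{dig}(x)$, $r(\delta(x))=\delta(x)$. For digits $5,6,7$, $\mathrm{flag}(\delta(x))$ is the OR of $\mathrm{flag}(x)$ and the corresponding statement with $r(x)$ in place of $w(x)$. For $8,9,\emptyset$ it is $0$. A marker with digit $8$ must have flag $1$.
\item $\rho$ preserves $\mathrm{sheet}$, and $z$ increases it by $1$. Moreover $z_\nu(x)=z^2(x)$ if $\mathrm{mark}(x)=\nu$, and $z_\nu(x)=z(x)$ otherwise.
\end{enumerate}

For an interval $I$, put $\Sigma_\nu(I)=\sum_{x\in I}(\one\{\mathrm{mark}(x)=\nu\}-\beta_\nu)$. By Rule~5, $z(I)\cup z_\nu(I)$ lies on other sheets and has $(1+\beta_\nu)|I|+\Sigma_\nu(I)$ points. Hence a whole cycle of $\rho$ satisfies~\eqref{eq:over} exactly when $\Sigma_\nu>0$. An interval that misses at least two points of its cycle satisfies~\eqref{eq:over} exactly when $\Sigma_\nu>1$.

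\subsection{The halting case}

Take an action on a set $\mathcal X$ that satisfies all clauses, and use the points $\mathcal X\times\mathbb Z_N\times\mathbb Z_{K+1}\times\mathbb Z_3$. Call the last three coordinates column, row and sheet, and let $\rho,\delta,z$ increase them by one. The markers form column $0$. Let $g$ act on $\mathcal X$ by $s_j$ in column $j$, and trivially in unused columns.

Row $0$ has no tokens. Row $j\ge1$ has a token at every $10^{j-1}$-th point of a block, so it carries the $j$-th digit of $N$. In each row, let $r$ act as the part of the current word read so far. The rules determine everything else, and they all hold.

Here $|\Sigma_\nu|\le1$ on every interval and $\Sigma_\nu=0$ on every cycle. An interval that is not a cycle contributes at most $3(|I|-1)+2+(1+\beta_\nu)|I|+1$ to the left side of~\eqref{eq:over}. Splitting an arbitrary set into maximal intervals shows that no set is overloaded.

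\subsection{The non-halting case}

Suppose that all but a fraction $\epsilon$ of the points obey the rules and lie in no overloaded interval of at most $N+2$ points. Call $x$ \emph{good} if this is true of all points within a sufficiently large word distance of $x$, depending only on $N$. All but a fraction $O_N(\epsilon)$ of the points are good.

Near a good point, the sum $\Sigma_\nu$ along any $N+1$ or fewer consecutive steps of $\rho$ is at most $1$. This is immediate if the cycle has more than $N+2$ points. Otherwise the cycle has $\Sigma_\nu\le0$, so whole turns may be deleted. A remaining interval with $\Sigma_\nu>1$ must then miss at least two points of the cycle, and it would be overloaded. It follows that blocks have length $N-1$, $N$ or $N+1$.

By Rules 1--3, $\delta$ maps a block with $T>0$ tokens and digit $T\bmod10$ to a block with $\lfloor T/10\rfloor$ tokens. It maps an empty block to a full one, whose digit must be $0$. So the length is exactly $N$, and along $\delta$ the label $\mathrm{dig}$ cycles through $\emptyset$ and the digits of $N$.

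Let $\mathcal X$ be the set of markers with $\mathrm{dig}=\emptyset$. Its density is $1/(N(K+1))-O_N(\epsilon)$ or more. For good $x\in\mathcal X$, Rules 1 and 4 give $r(\delta^j(x))=\delta^j(w(x))$ by induction, where $w$ is the part of the current word read so far. The flags thus evaluate the clauses at $x$, and all of them hold. In particular, each word $\rho^jg\rho^{-j}$ maps the good points of $\mathcal X$ into $\mathcal X$.

Alter these maps on a fraction $O_N(\epsilon)$ of the points to obtain permutations of $\mathcal X$. They satisfy the clauses of Theorem~\ref{thm:AL} outside a fraction $O_N(\epsilon)$. If $\TM$ does not halt, $\epsilon$ is therefore bounded away from zero.

\subsection{Conversion to positive clauses}

Encode each bit of each label by a new permutation, with the bit equal to $1$ at its fixed points. In the halting model, let this permutation agree with $z$ elsewhere. The rules now form a fixed Boolean combination of statements $w(x)=x$. Write it in conjunctive normal form, and make three replacements.
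\begin{itemize}
\item Replace each generator $s$ other than $\rho,z,z_0,z_1$ by $s'z^{-1}$, with $s'$ a new generator.
\item Replace each statement $w(x)\ne x$ by ``$wt_w$ fixes $x$'', with $t_w$ a new generator.
\item Replace each inverse $s^{-1}$ by a new generator $\bar s$, and add the clause ``$s\bar s$ fixes $x$''. An empty word is written as $z\bar z$.
\end{itemize}

In the halting model all the maps commute with $z$, and each $s'=sz$ changes the sheet. Let $t_w$ be $w^{-1}$ on the points moved by $w$, and $z$ elsewhere. Then all generators are derangements and all positive clauses hold.

Conversely, if $wt_w$ fixes $x$ and $t_w$ does not, then $w(x)\ne x$. So in any action the rules hold at every point that is farther than a fixed distance from all defective points. This proves both claims. \hfill$\square$

\section{Proof of Lemma~\ref{lem:hash}}
\label{app:hash}

The formula for $Z$ is the definition of conditional entropy. Write $\mathbb P(B)$ for $\mathbb P(X\in B)$, and note that there are $2^{O(n\log\ell)}$ vectors $t$. We repeatedly use the bound $\Ex\max_j\log U_j\le\log\sum_j\Ex U_j$.

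Since $B_{t\wedge t'}=B_t\cap B_{t'}$, summing over the boxes inside each $B_{t\vee t'}$ gives
\[
\Ex\,\frac{\mathbb P(B_t)\,\mathbb P(B_{t'})}{\mathbb P(B_{t\vee t'})\,\mathbb P(B_{t\wedge t'})}\le1 .
\]
This proves the bound on $\Ex\xi$.

Fix $\omega$. For $Y'$ put $k(t)=\ell|t|+\eta\ell\,c_\omega(t)$. For $Y$ put $k(t)=\ell|t|$ if $t\le\one_S$, and $k(t)=\infty$ otherwise. We must show that the conditional entropy is $\Ex\max_t[\ell\gamma(t)-k(t)]+O(n\log\ell)$. Examining each linear form separately gives two facts.
\begin{enumerate}
\item[(i)] On a box $B_t$, the rounded view takes at most $2^{k(t)+O(n)}$ values.
\item[(ii)] Let each $t_p$ be the least level with $\|x_p-x_p'\|_\infty<q^{t_p}$. Then $x$ and $x'$ have the same rounded view with probability at most $2^{-k(t)+O(n)}$ over the coefficients.
\end{enumerate}

{\em Lower bound:} Let $E(x)$ be the set of inputs with the same view as $x$. For every $t$,
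\[
\log\frac{\mathbb P(E(x))}{\mathbb P(x)}\ge\ell\gamma(t)-\log\frac{\mathbb P(B_t(x))}{\mathbb P(B_t(x)\cap E(x))}.
\]
By (i), the last ratio has mean at most $2^{k(t)+O(n)}$. Maximizing over $t$ and averaging gives the lower bound.

{\em Upper bound:} Let $B_t^+(x)$ be the union of $B_t(x)$ and its adjacent boxes. The point $x'$ in (ii) lies in $B_t^+(x)$. Averaging over the coefficients therefore gives
\[
\Ex\,\frac{\mathbb P(E(x))}{\mathbb P(x)}\le2^{O(n)}\,2^{\max_t[\ell\gamma(t)-k(t)]}\sum_t\frac{\mathbb P(B_t^+(x))}{\mathbb P(B_t(x))}.
\]
Each ratio in the sum has mean at most $3^{3nL}$ over $x$. Jensen's inequality completes the proof. \hfill$\square$

\section{Proof of Lemma~\ref{lem:rigid}}
\label{app:rigid}

For each $A\subseteq\Omega$, fix a maximizer $t^A$ in the definition of $\varphi(A)$. Put $D(\omega)=\varphi'(\omega)-\varphi(S)\ge0$ and $\bar D=\Ex_\omega D(\omega)+\xi$.

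\subsection{Increments and choice of a realization}

Groups do not meet $S$, so $e(t\vee t^S)\le\varphi'(\omega)+c_\omega(t)$. By~\eqref{eq:super},
\begin{equation}
e(t)\le e(t\wedge t^S)+c_\omega(t)+D(\omega)+\xi .
\label{eq:proj}
\end{equation}
Here $c_\omega(t)=O(|t|)$, and a singleton $\{p\}$ contributes at most $t_p$. Apply~\eqref{eq:proj} twice, with two copies of $\omega$ coupled to have disjoint hashed sets, and average. This gives
\begin{equation}
e(t)\le O(|t|)+2\bar D\qquad\text{for all }t .
\label{eq:crude}
\end{equation}

Next let $S_1\subseteq S_2$ be random sets, independent across slots. Assume that $S_2$ has at most one port per slot and contains each port with probability at most $\alpha$. Since the default state has probability $L\alpha$, we can couple $\omega$ with these sets so that $S_1\subseteq S$ and every slot meeting $S_2\setminus S_1$ is in the default state. Then~\eqref{eq:proj} with $t=t^{S_2}$ gives
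\begin{equation}
\Ex\varphi(S_2)-\Ex\varphi(S_1)\le\Ex\,t^{S_2}(S_2\setminus S_1)+\bar D .
\label{eq:lip}
\end{equation}
In particular $\Ex\varphi(S)\le nL+\bar D$.

Let $\Gamma=\Ex\varphi(S)-m\,\Ex\gamma(\one_R)$, with expectations over the fading only. By Lemma~\ref{lem:hash}, \eqref{eq:h1} and~\eqref{eq:h2}, there is a positive $\epsilon=o(1)$ such that, over $(X,V)$, the mean of $\bar D$ is at most $\epsilon n$ and the mean of $\Gamma$ is at least $(\alpha^2L/2-\epsilon)n$. Fix a realization at which $\Gamma-\bar D/\sqrt\epsilon$ is at least its mean. Since $\Gamma\le nL+\bar D$, it satisfies
\begin{equation}
\bar D=o(n),\qquad \Ex\varphi(S)\ge\alpha^2nL/2-o(n),\qquad m\,\Ex\gamma(\one_R)=O(n).
\label{eq:real}
\end{equation}

Let $t$ be the meet of at most three vectors with $e\ge0$. By~\eqref{eq:super} and~\eqref{eq:crude}, $e(t)\ge-O(n)$, that is, $m|t|\le m\gamma(t)+O(n)$. If such a random $t$ is supported on a set stochastically contained in $R$, then~\eqref{eq:real} gives
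\begin{equation}
\Ex|t|=O(n/m).
\label{eq:sparse}
\end{equation}

\subsection{A spectral bound}

Fix $s\in(0,\alpha]$. Let $\sigma_i\in\{0,1,\dots,L\}$ be independent across slots, with law $\pi$ giving mass $s$ to each port. Let $S_s$ be the set of selected ports, so that $S_\alpha$ has the law of $S$. For $p=(i,a)$, let $\psi_p\in[0,1]$ be the value of $t_p^{S_s}$ when $\sigma_i=a$, as a function of the other slots. Let $\mu_p$ be its mean, and $\bar\mu(s)$ the average of $\mu_p$ over $p$.

Put $\lambda=s/(1-s)\le1/7$. For $0\le\theta_a\le\zeta_a$, couple two copies of each $\sigma_i$ by the matrix
\[
(1+\lambda)\,\pi\otimes\pi-\lambda\,\mathrm{diag}(\pi)+\sum_a\theta_a(\one_a-\one_0)\otimes(\one_a-\one_0).
\]
For large $u$ this is a probability distribution with both marginals $\pi$. Both copies select port $a$ with probability $\theta_a$. Let $K_p(\theta)$ be the expected product of the two copies of $\psi_p$. Applying~\eqref{eq:sparse} to the meet of the two maximizers gives
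\begin{equation}
\sum_{p=(i,a)}\theta_aK_p(\theta)=O(n/m).
\label{eq:K}
\end{equation}

On mean-zero functions of one slot, the coupling acts as $-\lambda$ times the identity at $\theta=0$, and it has norm at most $1/2$ for large $u$. Its derivative in $\theta_b$ annihilates constants and has a norm $J$ depending only on $s$. Decompose $\psi_p$ orthogonally according to the set of slots involved. On a component with $k$ slots, the derivative of the product coupling has norm at most $Jk2^{1-k}\le J$. Hence $\partial K_p/\partial\theta_b$ is a quadratic form in $\psi_p$ of bounded norm.

Take every $\theta_a=\zeta_L=u/m$. Then~\eqref{eq:K} shows that $K_p(0)$ has average $o(1)$. If $\mathcal W_{p,k}$ is the squared norm of the components with $k$ slots, then
\[
K_p(0)=\sum_k(-\lambda)^k\mathcal W_{p,k}\ge\frac{\mu_p(\mu_p-s)}{1-s}+\lambda\,\Ex[\psi_p(1-\psi_p)]+(\lambda-\lambda^3)\sum_{k\ge2}\mathcal W_{p,k}.
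\]
Averaging over $p$ gives $\bar\mu(s)\le s+o(1)$.

For $s'<s$, obtain $S_{s'}$ by thinning $S_s$. Then~\eqref{eq:lip} gives
\[
\Ex\varphi(S_s)-\Ex\varphi(S_{s'})\le(s-s')\,nL\,\bar\mu(s)+o(n).
\]
Summing over finer and finer fixed partitions yields $\Ex\varphi(S_s)\le s^2nL/2+o(n)$. In particular
\begin{equation}
\Ex\varphi'(\omega)\le\alpha^2nL/2+o(n).
\label{eq:top}
\end{equation}
Taking $s=\alpha$ and $s'$ close to $\alpha$, and using~\eqref{eq:real}, we also get $\bar\mu(\alpha)=\alpha+o(1)$.

From now on $s=\alpha$. The lower bound on $K_p(0)$ shows that for all but $o(n)$ ports, the quantities $\mu_p-\alpha$, $\Ex[\psi_p(1-\psi_p)]$ and $\sum_{k\ge2}\mathcal W_{p,k}$ are all $o(1)$.

\subsection{Each port has a partner}

Take such a port and drop the index $p$. Let $h=\mu+\sum_jh_j(\sigma_j)$ be the projection of $\psi$ on the components with at most one slot, and let $\Theta=\sum_{j<k}h_jh_k$. Take the inner product of the identity
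\[
h^2-h=(\psi^2-\psi)+(\psi-h)(1-\psi-h)
\]
with $\Theta$. The left side gives $2\|\Theta\|_2^2$. The $h_j$ are independent and bounded by $1$, with total variance at most $1$, so $h$ and $\Theta$ have bounded fourth moments. By H\"older's inequality the right side is $o(1)$.

Thus $\sum_{j<k}\mathrm{Var}(h_j)\mathrm{Var}(h_k)=o(1)$, while $\sum_j\mathrm{Var}(h_j)=\alpha(1-\alpha)+o(1)$. A single $h_j$ therefore carries all but $o(1)$ of the variance. So $\psi$ is close to a $\{0,1\}$-valued function of one $\sigma_j$ with mean close to $\alpha$. Such a function is the indicator of one port.

We can therefore assign to every port $p$ a port $p^*$ in another slot, so that
\begin{equation}
\sum_p\epsilon_p=o(n),\qquad\text{where }\epsilon_p=\Ex\big|\psi_p-\one\{p^*\in S\}\big| .
\label{eq:dict}
\end{equation}

We claim that, uniformly over sets $A$ and vectors $t\le\one_A$ with $e(t)\ge0$,
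\begin{equation}
t\big(\{p:p^*\notin A\}\big)=o(n).
\label{eq:closed}
\end{equation}
Couple two copies $S,S'$, independently across slots, so that a port lies in both with probability $\zeta_L$ if it is in $A$ and with probability $\alpha$ otherwise. This is possible because $2L\alpha\le1$. Then~\eqref{eq:sparse} applies to $t\wedge t^S\wedge t^{S'}$. If $p^*\notin A$, the $p$-th coordinate of this vector has mean at least $\zeta_Lt_p(\alpha-2\epsilon_p)$. Since $m\zeta_L=u$, the claim follows.

\subsection{Partners form links}

Put $F(A)=\Ex\varphi(S\cap A)$. For $A'\subseteq A$, \eqref{eq:lip} and~\eqref{eq:closed} give, uniformly,
\begin{equation}
F(A)-F(A')\le\alpha^2\,\big|\{p\in A\setminus A':p^*\in A\}\big|+o(n).
\label{eq:F}
\end{equation}

Choose one root on each cycle of the map $p\mapsto p^*$, and let the depth of a port be its number of steps to a root. Fix $k\ge2$ and sort the ports into classes $0,\dots,k-1$ by depth modulo $k$, shifted so that class $0$ has at most $nL/k$ ports. Starting from the empty set, add the classes in decreasing order and apply~\eqref{eq:F} each time. Only roots and ports of class $0$ contribute. Hence
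\[
\alpha^2nL/2-o(n)\le F(\Omega)\le\alpha^2\big(\text{number of cycles}+nL/k\big)+o(n).
\]
As $k$ is arbitrary, there are $nL/2-o(n)$ cycles. Every cycle has at least two ports, so all but $o(n)$ ports lie in cycles of length two.

To identify the colors, fix port numbers $a,b$ with $a+b\le L$, so that $m\zeta_a\zeta_b\ge u$. Take $\theta_a=\zeta_a$, $\theta_b=\zeta_b$, and all other $\theta$ equal to zero. Let $p$ have number $a$ and $p^*$ have number $b$. If $\psi_p$ were exactly $\one\{p^*\in S\}$, then $K_p$ would equal $\theta_b$. The bound on the derivative therefore gives $\partial K_p/\partial\theta_b\ge1-O(\sqrt{\epsilon_p})$. Since $K_p\ge0$ at $\theta_b=0$, we get $K_p\ge\zeta_b/2$ whenever $\epsilon_p$ is small. By~\eqref{eq:K} and~\eqref{eq:dict}, there are only $o(n)$ such ports $p$.

So all but $o(n)$ of the two-cycles have $a+b\ge L+1$. The average port number is $(L+1)/2$, and hence all but $o(n)$ have $a+b=L+1$. These two-cycles form $\Lk$. This proves (a), and~\eqref{eq:top} gives (c).

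\subsection{Proof of (b)}

Let $\Lambda\subseteq\Lk$, and identify it with its set of ports. Remove from $\Omega$ one end of each link outside $\Lambda$, and then remove all remaining ports outside $\Lambda$. By~\eqref{eq:F}, the first step lowers $F$ by at most $\alpha^2(|\Lk|-|\Lambda|)+o(n)$, and the second by $o(n)$. Hence, uniformly in $\Lambda$,
\begin{equation}
F(\Lambda)\ge\alpha^2|\Lambda|-o(n).
\label{eq:FL}
\end{equation}

Fix $k$, and take independent copies $S^1,\dots,S^k$ of $S$. Let $\Lambda_j$ consist of the links of $\Lambda$ that lie inside none of $S^1,\dots,S^{j-1}$, and put $t_{(j)}=t^{S^j\cap\Lambda_j}$. By~\eqref{eq:FL},
\[
\Ex\,e(t_{(j)})\ge\alpha^2(1-\alpha^2)^{j-1}|\Lambda|-o(n).
\]
By~\eqref{eq:closed}, all but $o(n)$ of the mass of $t_{(j)}$ lies on the links of $\Lambda_j\setminus\Lambda_{j+1}$. These sets are disjoint, so the meet of $t_{(j)}$ with the join of the earlier vectors has mass $o(n)$. By~\eqref{eq:super} and~\eqref{eq:crude},
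\[
\varphi(\Lambda)\ge e\big(t_{(1)}\vee\dots\vee t_{(k)}\big)\ge\sum_je(t_{(j)})-o(n).
\]
Taking expectations gives $\varphi(\Lambda)\ge(1-(1-\alpha^2)^k)|\Lambda|-o(n)$. Since $k$ is arbitrary, (b) follows. \hfill$\square$

\end{document}
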